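\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\T}{{\cal T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Branched Grain Boundary Networks\\ on Frozen Topographies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the ground state energy of the Bowick--Nelson--Travesset model of
interacting disclinations on an arbitrary closed oriented surface, to leading
order in its size $R$. No ansatz is made for the number or the positions of
the defects. The energy is $\frac{\pi}{3}\T\sqrt{K_0E_{core}}\,R+o(R)$, where
$K_0$ is the Young's modulus, $E_{core}$ is the core energy and $\T$ is the
minimum of a branched transport problem whose line tension we compute exactly.
We prove that the defects condense on an optimal network of grain boundaries,
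and that this network has infinite length in every curved region. On the
sphere, the least elastic coefficient attainable with $N$ disclinations is
$C\sim\pi\T^2/N$. This answers the question of how well discrete defects can
screen Gaussian curvature.
\end{abstract}

\section{Introduction}

Crystalline order on a curved surface is frustrated, and topological defects
are present even in the ground state \cite{BG}. Disclinations carry quantized
charges, while the Gaussian curvature they must cancel is spread smoothly over
the surface. Any fixed number of them therefore leaves an elastic energy of
order $R^2$, where $R$ is the size of the surface. A large crystal relieves
this stress by creating more defects, and one would like to know how many
there are, where they go and what they cost.

Dodgson and Moore \cite{DM} proposed that the twelve disclinations of a
spherical crystal are screened by dislocations. Bowick, Nelson and Travesset
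\cite{BNT} formulated the problem in terms of disclinations alone, and
measured the elastic energy on the sphere by a dimensionless coefficient $C$.
They found $C=0.604$ for the icosahedron, $C=0.255$ for twelve straight grain
boundaries containing $972$ defects, and $C=0.170$ for a pattern of stars
containing $252$. They saw signs of branching, and left open both the
structure of the ground state as $R\to\infty$ and the accuracy with which
$C=0$ can be approached.

The finite grain boundaries, or {\em scars}, were later observed by Bausch
{\em et al.} \cite{Bausch}, and they are expected to make the energy linear in
$R$ \cite{Nelson}. Travesset computed the energy of $m$ straight boundaries
radiating from a disclination in the plane \cite{Tr1}, and proposed a
geometrical ansatz for large crystals on curved surfaces \cite{Tr2}. Azadi and
Grason \cite{AG} analyzed patterns of scars on a spherical cap.
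Garc\'{\i}a-Aguilar, Fonda and Giomi \cite{GFG} treated the scars as a flux
between prescribed sources and sinks, which leaves an energy of order $R^2$.
These analyses rest on trial configurations, continuum approximations or
numerical minimization. We know of no matching lower bound valid for all
configurations.

More is known rigorously in flat space. Lauteri and Luckhaus \cite{LL} derived
the Read--Shockley law \cite{RS}, up to constant factors, from a nonlinear
model of dislocations. Fortuna, Garroni and Spadaro \cite{FGS} showed that
this model converges to an interfacial energy, whose tension is defined
implicitly by a cell problem. Spadaro \cite{Spadaro} has recently proved that,
for isotropic and strictly concave tensions, planar minimizers with finitely
many boundary orientations have finite length.

A rough estimate, which is not used in the proofs, shows why curvature changes
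the picture. A boundary with misorientation $\pi\theta/3$ can be made of
five--seven pairs of length $\theta\ell$, spaced a distance $\ell$ apart. Its
energy per unit length is of order
$K_0\theta^2\ell\ln(1/\theta)+E_{core}/\ell$, or, at the best spacing,
\be
\sqrt{K_0E_{core}}\;\theta\sqrt{\ln(1/\theta)}\ .
\ee
Merging two weak boundaries thus saves energy. On the other hand, boundaries
must reach every part of the surface if the $R^2$ term is to disappear. Doing
this with $m\to\infty$ straight arms costs of order $R\sqrt{\ln m}$. A tree
whose $j$-th generation has $4^j$ branches, of length $2^{-j}R$ and
misorientation $\theta\sim4^{-j}$, costs only $R\sum_j2^{-j}\sqrt j$, and the
sum converges. This is the mechanism of branched transport, studied by Xia
\cite{Xia} and by Maddalena, Solimini and Morel \cite{MSM}.

We show here that the model of Ref.~\cite{BNT} reduces exactly to such a
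problem as $R\to\infty$. The main new ingredient is a sharp lower bound.
Pressure and bond angle are conjugate harmonic functions, up to a curvature
term, and the number of defects is the area swept out by this pair. The core
energy can then be written as a gradient energy and combined with the elastic
energy point by point.

Section~\ref{S:model} defines the model and states the results. The lower
bound is proved in section~\ref{S:lower} and the matching upper bound in
section~\ref{S:upper}. Section~\ref{S:ground} treats the structure of the
ground state, the sphere, and dislocations of fixed length. Two appendices
contain the estimates needed for the upper bound.

\section{Free Energy}\label{S:model}

\subsection{The defect model}

Let $\Sigma$ be a smooth, closed, connected and oriented Riemannian surface,
with Gaussian curvature $K$ and Euler characteristic $\chi$. The crystal lives
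on $\Sigma$ dilated by a factor $R$, but all integrals below are taken on
$\Sigma$ itself. The defect charge and the background charge are
\be
\mu=\sum_{i=1}^Nq_i\delta_{x_i}\ ,\qquad \kappa=\frac3\pi K\,dA\ ,
\ee
with $q_i=\pm1$ and $\sum_iq_i=6\chi$. The number $N$ and the positions $x_i$
are free. Positions may coincide, so a defect of charge $q$ is allowed and
counts as $|q|$ defects. The energy of Ref.~\cite{BNT} is
\be\label{energy}
E=\frac{\pi^2K_0}{9}R^2\int u^2\,dA+N\,E_{core}\ ,\qquad
\Delta u=\mu-\kappa\ ,\quad \int u\,dA=0\ ,
\ee
where $u$ is proportional to the local pressure. On the unit sphere the first
term is written $C\pi K_0R^2/36$, so that $C=4\pi\int u^2dA$. There is only
one dimensionless parameter, since
\be\label{scaled}
E=\frac\pi3\sqrt{K_0E_{core}}\,R\,F_\eps\ ,\qquad
F_\eps=\frac1\eps\int u^2\,dA+\eps N\ ,\qquad
\eps=\frac{3}{\pi R}\sqrt{\frac{E_{core}}{K_0}}\ .
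\ee
Large radius and small core energy are both the limit $\eps\to0$. A ground
state exists for every $\eps>0$, because $F_\eps$ bounds $N$ and is continuous
in the positions.

We write $\la\sigma,\vp\ra=\int\vp\,d\sigma$. For a neutral charge
distribution $\sigma$ we use the norm
\be\label{norm}
\|\sigma\|=\|\Delta^{-1}\sigma\|_{L^2}
=\sup\Big\{\la\sigma,\vp\ra:\ \int\vp\,dA=0,\ \|\Delta\vp\|_{L^2}\le1\Big\}\ ,
\ee
so that $\int u^2dA=\|\mu-\kappa\|^2$. By elliptic regularity these test
functions obey $\|\vp\|_{H^2}\le c$. The letter $c$ denotes positive constants
independent of $\eps$.

\subsection{The network model}

A {\em network} $T$ consists of a set $\Gamma$, contained in countably many
Lipschitz curves, a unit tangent ${\bf t}$ and a real function $\theta$ with
$\int_\Gamma|\theta|\,dl<\infty$. Here $dl$ is one-dimensional Hausdorff
measure, and $T$ is a rectifiable current of finite mass. We interpret
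$\pi\theta/3$ as the misorientation across $\Gamma$. The charge $\partial T$
deposited by the network is defined by
\be
\la\partial T,\vp\ra=\int_\Gamma\theta\,\partial_{\bf t}\vp\,dl\ .
\ee
An edge from $x$ to $y$ with constant $\theta$ deposits
$\theta(\delta_y-\delta_x)$. We say that $T$ {\em screens} the curvature if
\be\label{screen}
\nu+\partial T=\kappa
\ee
for some finite sum $\nu$ of integer point charges. Define the line tension
\be\label{tension}
\tau(\theta)=\left(\frac{2}{\pi^3}\sum_{n=1}^\infty
\frac{\sin^2\pi n\theta}{n^3}\right)^{1/2}
\ee
and set
\be
M(T)=\int_\Gamma\tau(\theta)\,dl\ ,\qquad
\T=\inf\{M(T):\ T\mbox{ screens the curvature}\}\ .
\ee
The function $\tau$ is continuous, even and of period one, and it vanishes
only at the integers. It is subadditive by Minkowski's inequality. For small
$\theta$ it behaves as $|\theta|\sqrt{(2/\pi)\ln(1/|\theta|)}$, so that
$\tau(\theta)\le c|\theta|^{3/4}$.

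We shall prove the following statements.

\medskip\noindent
{\bf (A)} {\em The number $\T$ is finite, is attained by some network, and is
positive unless $K\equiv0$. As $\eps\to0$, $\min F_\eps\to\T$. At fixed $K_0$
and $E_{core}$, the ground states have}
\be\label{main}
E=\frac\pi3\,\T\sqrt{K_0E_{core}}\;R+o(R)\ ,\qquad
N=\frac\pi6\,\T\sqrt{\frac{K_0}{E_{core}}}\;R+o(R)\ .
\ee

\noindent
{\bf (B)} {\em Every sequence of configurations with $\eps\to0$ and
$F_\eps\to\T$ has a subsequence along which the defect density
$\eps\sum_i\delta_{x_i}$ and the elastic energy density $\eps^{-1}u^2dA$ both
converge weakly to $\frac12\tau(\theta)\,dl$ on an optimal network.}

\medskip\noindent
{\bf (C)} {\em The part of this network on which $\tau(\theta)>0$ has infinite
length in every open set where $K$ does not vanish identically.}

\medskip\noindent
{\bf (D)} {\em On the unit sphere let $C_N$ be the least value of $C$
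attainable with $N$ disclinations, $N$ even. Then}
\be\label{CN}
\lim_{N\to\infty}N\,C_N=\pi\T^2\ \ge\ \frac{468}{35}\,\zeta(3)>16\ .
\ee

\section{The bond angle: A lower bound on the energy}\label{S:lower}

\subsection{Counting defects}

Let $*$ be the Hodge operator, so that $*du=u_x\,dy-u_y\,dx$ in isothermal
coordinates. Fix a point $p$, put $\nu_0=6\chi\,\delta_p$, and let
$\Delta u_0=\nu_0-\kappa$. The form $*d(u-u_0)$ is closed away from $p$ and
the defects, and has integer circulation about each of these points. We can
make all its periods integers by adding a harmonic form $h$ whose periods on a
fixed homology basis lie in $[0,1)$. On the sphere $h=0$. There is then a
function $\omega$, defined modulo one and smooth away from these points, with
\be\label{angle}
d\omega=*du+\alpha\ ,\qquad \alpha=h-*du_0\ ,\qquad d\alpha=\kappa-\nu_0\ .
\ee
The quantity $\pi\omega/3$ plays the role of the bond angle. The form $\alpha$
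is integrable and is smooth away from $p$. It depends on the configuration
only through $h$, which stays in a bounded subset of a finite-dimensional
space.

We probe $\omega$ with real trigonometric polynomials
\be\label{probe}
\psi(\omega)=\sum_{k\in2\pi{\mathbb Z},\ k\ne0}\psi_ke^{ik\omega}\ ,\qquad
\sum_{k>0}k^3|\psi_k|^2=1\ .
\ee
The Cauchy--Schwarz inequality and its case of equality give, for all $\omega$
and $\theta$,
\begin{align}
\sup_\psi|\psi(\omega+\theta)-\psi(\omega)|
&=2\Big(\sum_{k>0}\frac{|e^{ik\theta}-1|^2}{k^3}\Big)^{1/2}=\tau(\theta)\ ,
\label{sup1}\\
\sup_\psi|\psi'(\omega)|&=2\Big(\sum_{k>0}\frac1k\Big)^{1/2}=\infty\ .
\label{sup2}
\end{align}
One countable family of $\psi$, dense in each degree, suffices for all these
suprema.

Next we extend $\psi$ to a nearly holomorphic function of $u+i\omega$.
Extensions of this kind were used by Dyn'kin \cite{Dynkin} to prove
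inequalities for rational functions, and their role here resembles that of the
entropies of Jin and Kohn \cite{JK}. Let $f(x)=e^x$ for $x\le0$ and
$f(x)=(1+2x+2x^2)e^{-x}$ for $x\ge0$, and put
\be
\Phi(u,\omega)=X+iY=\sum_k\psi_k\,e^{ik\omega}f(ku)\ .
\ee
This function and its first two derivatives are bounded and continuous, and
$\Phi(0,\omega)=\psi(\omega)$. Since $f'-f$ vanishes for $x\le0$ and equals
$-4x^2e^{-x}$ for $x\ge0$,
\be
|\Phi_u+i\Phi_\omega|=2|u|\,b\ ,\qquad
b(u,\omega)=2|u|\,\Big|\sum_{k:\ ku>0}k^3\psi_k\,e^{ik\omega-ku}\Big|\ .
\ee
The weight $b$ is bounded. By Parseval's identity,
\be\label{mass}
\int_0^\infty\!du\int_0^1\!d\omega\;b^2
=4\sum_{k>0}k^6|\psi_k|^2\int_0^\infty u^2e^{-2ku}\,du=1\ ,
\ee
and the integral over $u<0$ is also one.

Now regard $X$, $Y$ and $b$ as functions on $\Sigma$, through $u$ and
$\omega$. Eq.~(\ref{angle}) gives
\be
\Xi\equiv dX+*dY-X_\omega\,\alpha-Y_\omega\,{*\alpha}
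=(X_u-Y_\omega)\,du+(X_\omega+Y_u)\,{*du}\ .
\ee
The forms $du$ and $*du$ are orthogonal and have equal length. Hence
\be\label{pointwise}
|\Xi|=2|u|\,b\,|du|\ .
\ee

The factor $b|du|$ counts the defects. To see this, let
$g(u,\omega)=\int_0^ub^2(v,\omega)\,dv$, a bounded function which converges
uniformly as $u\to\pm\infty$. Near a point of net charge $q\ne0$ we have
$u\simeq(q/2\pi)\ln r$, and $\omega$ winds $q$ times. By Eq.~(\ref{mass}),
$\oint g\,d\omega$ around a shrinking counterclockwise circle tends to $-|q|$,
for either sign of $q$. Let $\vp\ge0$ be smooth and vanish near $p$. Stokes'
theorem, applied to $\vp\,g\,d\omega$ outside these circles, gives
\be\label{count}
\int\vp\,b^2\,du\wedge d\omega=\la|\mu|,\vp\ra-\int g\,d\vp\wedge d\omega\ .
\ee
Since $du\wedge d\omega=|du|^2dA+du\wedge\alpha$, we obtain
\be\label{count2}
\int\vp\,b^2|du|^2\,dA\le\sum_i\vp(x_i)+c\,\Big(1+\int|du|\,dA\Big)\ ,
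\ee
where $c$ depends on $\vp$ and $\psi$ but not on the configuration.

\subsection{A single grain boundary}

The origin of Eq.~(\ref{tension}) is clearest on a flat cylinder, with
coordinates $s$ (modulo $L$) and $y\in{\mathbb R}$. Take any $N$ defects for
which $u$ is square integrable. Then $u$ decays exponentially at both ends, we
may set $\alpha=0$, and $\omega$ tends to constants $\omega_\pm$ as
$y\to\pm\infty$. Eq.~(\ref{count}) becomes $\int b^2|du|^2dA\le N$. The $dy$
component of $\Xi$ is $\partial_yX+\partial_sY$, whose integral is
$L[\psi(\omega_+)-\psi(\omega_-)]$. Eqs.~(\ref{pointwise}) and (\ref{sup1})
and the Cauchy--Schwarz inequality then give
\be\label{cylinder}
N\int u^2\,dA\ \ge\ \frac14L^2\,\tau(\omega_+-\omega_-)^2\ .
\ee

Compare this with the periodic wall of charges $\pm1$ at $s=\pm\theta\ell/2$
(modulo $\ell$) on the line $y=0$, whose energy was computed by Li \cite{Li}.
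Its potential is
\be\label{wallU}
U=\frac1{2\pi}\ln\left|\frac{\sin\pi(z/\ell-\theta/2)}
{\sin\pi(z/\ell+\theta/2)}\right|
=\sum_{k\ne0}\frac{i\sin(k\theta/2)}{|k|}\,e^{(iks-|ky|)/\ell}\ ,
\ee
with $z=s+iy$ and $k\in2\pi{\mathbb Z}$. It has $\omega_+-\omega_-=\theta$,
and
\be\label{wallE}
\int_0^\ell ds\int dy\;U^2
=\ell^2\sum_{k\ne0}\frac{\sin^2(k\theta/2)}{|k|^3}
=\frac18\,\ell^2\tau(\theta)^2\ .
\ee
With $N=2L/\ell$ this is equality in Eq.~(\ref{cylinder}). The straight
periodic wall is therefore an exact minimizer among all two-dimensional
arrangements with the same $N$ and the same misorientation. The best spacing
is $\ell=4\eps/\tau(\theta)$, where the two terms of $F_\eps$ each contribute
$\tau(\theta)/2$ per unit length.

\subsection{General Surfaces}

Consider any sequence of configurations on $\Sigma$ with $\eps\to0$ and
$F_\eps$ bounded. Then $u\to0$ in $L^2$. Passing to a subsequence, we may
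assume that $h$ converges and that
\be
\eps^{-1}u^2\,dA\to\lambda_1\ ,\qquad \eps\sum_i\delta_{x_i}\to\lambda_2
\ee
weakly as measures. The measures $\eps\Delta u$ have bounded total variation,
and $\Delta^{-1}$ maps such families to precompact subsets of $W^{1,1}$. Since
$\eps u\to0$, it follows that $\eps\int|du|\,dA\to0$. For any $w>0$,
Eq.~(\ref{pointwise}) gives $|\Xi|\le u^2/(w\eps)+w\eps\,b^2|du|^2$. Together
with Eq.~(\ref{count2}) this yields
\be\label{Xibound}
\limsup\int\vp\,|\Xi|\,dA\le\la\lambda,\vp\ra\ ,\qquad
\lambda=w^{-1}\lambda_1+w\lambda_2\ .
\ee

We first show that the bond angle converges. In an isothermal chart the two
components of $dX+*dY$ are the real and imaginary parts of
$2\bar\partial(X+iY)$. By Eq.~(\ref{Xibound}), the bounded functions $X+iY$
have $\bar\partial$-derivatives bounded in $L^1$, locally away from $p$. After
multiplication by a cutoff they are convolutions of $1/\pi z$ with a bounded
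family in $L^1$, so they are locally precompact in $L^1$. Moreover
$|X+iY-\psi(\omega)|\le c|u|\to0$ in $L^2$. Taking $\psi$ proportional to
$\cos2\pi\omega$ and to $\sin2\pi\omega$, we find that $\omega$ converges
almost everywhere along a further subsequence.

For the rest of this section $\omega$ and $\alpha$ denote the limits. For
every $\psi$, the functions $X$, $Y$, $X_\omega$ and $Y_\omega$ converge
boundedly in measure to $\psi(\omega)$, $0$, $\psi'(\omega)$ and $0$. Hence
$\Xi$ converges as a distribution, and Eq.~(\ref{Xibound}) gives the
inequality of measures
\be\label{limitineq}
|D\psi(\omega)-\psi'(\omega)\,\alpha\,dA|\le\lambda\ ,
\ee
where $D$ is the distributional derivative. It holds at first away from $p$.
Because $\psi(\omega)$ is bounded and $\alpha$ is integrable, the point $p$ is
removable, and $\psi(\omega)$ has bounded variation on $\Sigma$.

We may choose a bounded real representative of $\omega$ which also has bounded
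variation. This is a standard lifting, used also in Ref.~\cite{Spadaro}. By
the coarea formula the set $\{\cos2\pi\omega>t\}$ has finite perimeter for
some $|t|<1/2$. On this set, and separately on its complement, a branch of
$\omega$ is a smooth function of $(\cos2\pi\omega,\sin2\pi\omega)$, and we
join the two branches.

The derivative of a function of bounded variation is the sum of a jump part,
carried by a rectifiable set $\Gamma$, and a diffuse part which vanishes on
sets of finite length \cite{AFP}. We can therefore write
\be\label{decomp}
D\omega=\alpha\,dA+D_0+\theta\,{\bf n}\,dl|_\Gamma\ ,
\ee
where $D_0$ is diffuse, ${\bf n}$ is the normal to $\Gamma$ and
$\theta=\omega^+-\omega^-$ is the jump. The chain rule
\cite[Theorem 3.96]{AFP} states that
\be
D\psi(\omega)-\psi'(\omega)\,\alpha\,dA
=\psi'(\omega)\,D_0+[\psi(\omega^+)-\psi(\omega^-)]\,{\bf n}\,dl|_\Gamma\ ,
\ee
with $\omega$ understood as its approximate limit off $\Gamma$. The two terms
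are mutually singular, so each is bounded by $\lambda$. Now take the supremum
over the countable family of $\psi$. Since $\lambda$ is finite,
Eq.~(\ref{sup2}) forces $D_0=0$. Thus no part of the lattice rotation can be
carried by a diffuse cloud of dislocations at this energy. Eq.~(\ref{sup1})
gives
\be\label{lower}
w^{-1}\lambda_1+w\lambda_2\ \ge\ \tau(\theta)\,dl|_\Gamma
\qquad\mbox{for all }w>0\ .
\ee

Finally we identify the jumps with a transport network, as is done in the
plane in Ref.~\cite{BRW}. Let ${\bf t}$ be ${\bf n}$ rotated clockwise by a
right angle. For smooth $\vp$ we have $\int D\omega\wedge d\vp=0$, so
Eqs.~(\ref{decomp}) and (\ref{angle}) give
\be
\int_\Gamma\theta\,\partial_{\bf t}\vp\,dl=\int\alpha\wedge d\vp
=\la\kappa-\nu_0,\vp\ra\ .
\ee
The network $T=(\Gamma,{\bf t},\theta)$ therefore screens the curvature.
Taking $w=1$ in Eq.~(\ref{lower}), we conclude that
\be\label{liminf}
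\liminf F_\eps\ \ge\ M(T)\ \ge\ \T
\ee
along the subsequence. As the original sequence was arbitrary,
$\liminf\min F_\eps\ge\T$.

\section{Branched networks: An upper bound on the energy}\label{S:upper}

\subsection{Finite networks}

We use the dyadic construction familiar from branched transport \cite{Xia}.
Fix a smooth triangulation of $\Sigma$, and divide each reference triangle
repeatedly into four by joining the midpoints of its sides. Generation $j$ has
at most $c\,4^j$ cells $Q$. Let $x_Q$ be the image of the centroid of $Q$, and
put $\kappa_j=\sum_Q\kappa(Q)\,\delta_{x_Q}$. We show in
Appendix~\ref{A:local} that
\be\label{quadrature}
\|\kappa-\kappa_j\|\le c\,4^{-j}\ .
\ee

Let $Z_j$ be the network which joins the center of each cell of generation $j$
to the centers of its three corner subcells $Q'$, by shortest geodesics with
$\theta=\kappa(Q')$. The middle subcell has the same center as its parent, so
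$\partial Z_j=\kappa_{j+1}-\kappa_j$. There are at most $c\,4^j$ edges, with
lengths comparable to $2^{-j}$ and with $|\theta|\le c\,4^{-j}$. Consequently
\be\label{tail}
\int_{Z_j}|\theta|\,dl\le c\,2^{-j}\ ,\qquad M(Z_j)\le c\,2^{-j/2}\ .
\ee
Thus $\sum_{j\ge m}Z_j$ is a network which deposits $\kappa-\kappa_m$ at a
cost of at most $c\,2^{-m/2}$.

Call a network $S$ {\em finite} if it consists of finitely many short geodesic
edges $e$, which meet only at their end points and carry constants
$0<|\theta_e|\le1/2$. Short means less than a fixed small fraction of the
injectivity radius. Let $\T_m$ be the infimum of $M(S)$ over finite networks
such that
\be\label{finite}
\nu+\partial S=\kappa_m
\ee
for some integer point charges $\nu$. Any finite sum of shortest geodesics
obeying Eq.~(\ref{finite}) can be put in this form without raising its cost.
One subdivides the edges, merges those that overlap, and absorbs the nearest
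integer to each $\theta_e$ into $\nu$. Joining $p$ to every $x_Q$ shows that
$\T_m<\infty$. We claim that
\be\label{Tm}
|\T-\T_m|\le c\,2^{-m/2}\ .
\ee

Adding $\sum_{j\ge m}Z_j$ to $S$ gives $\T\le\T_m+c\,2^{-m/2}$, so that $\T$
is finite. For the converse we use the approximation theorem of Chambolle,
Ferrari and Merlet \cite{CFM}, which states the following. Let $H$ be even,
lower semicontinuous and subadditive, with $H(0)=0$ and
$H(\theta)\ge c|\theta|$. Let a rectifiable current in Euclidean space have
polyhedral boundary and finite cost $\int H(\theta)\,dl$. Then for each
$\eta>0$ there is a polyhedral current with the same boundary, supported
within a distance $\eta$ of the original, whose cost is larger by at most
$\eta$.

Embed $\Sigma$ isometrically in a Euclidean space, and let $T$ screen the
curvature. The network $T-\sum_{j\ge m}Z_j$ has boundary $\kappa_m-\nu$, a
finite sum of point charges. Apply the theorem to it with
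$H=\tau+\eta|\theta|$. Move each vertex of the resulting polygonal network to
the nearest point of $\Sigma$, and replace each segment by a shortest
geodesic. This preserves the boundary and multiplies lengths by at most
$1+c\eta$. Letting $\eta\to0$ gives $\T_m\le M(T)+c\,2^{-m/2}$, which proves
Eq.~(\ref{Tm}).

\subsection{Large number of defects}

We now replace each edge by a wall. Let $e$ be a short edge from $x$ to $y$,
of length $L_e$, with $|\theta_e|\le1/2$. Divide it into $n_e$ intervals of
length $\ell_e=L_e/n_e$. In each interval place charges $\pm1$ at signed
distances $\pm\theta_e\ell_e/2$ from the midpoint. Let $\mu_e$ be this set of
$2n_e$ defects, and let
\be
\sigma_e=\mu_e-\theta_e(\delta_y-\delta_x)
\ee
be its difference from the charge that the edge deposits. Two estimates are
needed. The first, proved in Appendix~\ref{A:local}, holds uniformly for all
such edges:
\be\label{edge}
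|\la\sigma_e,\vp\ra|\le c\,|\theta_e|^{7/8}L_e\,n_e^{-1/2}\,
\|\vp\|_{H^2(B_e)}\ ,
\ee
where $B_e$ is the disc of radius $2L_e$ about the midpoint of $e$. The
second, proved in Appendix~\ref{A:wall}, has the sharp constant. For a fixed
finite network $S$, with $n_e=\lceil L_e\tau(\theta_e)/4\eps\rceil$,
\be\label{sharp}
\limsup_{\eps\to0}\ \frac1\eps\,\Big\|\sum_{e\in S}\sigma_e\Big\|^2
\le\frac12M(S)\ ,\qquad
\lim_{\eps\to0}\ \eps\sum_{e\in S}2n_e=\frac12M(S)\ .
\ee

Fix a large $m$ and a finite network $S$ obeying Eq.~(\ref{finite}). Choose
$J$ with $2^{-J}\le\eps^{1/3}<2^{1-J}$. Our trial state consists of $\nu$, the
walls on $S$, and walls on $Z_j$ for $m\le j<J$, with
$n_e=\lceil2^{-5j/2}/\eps\rceil$ on each edge of $Z_j$. Its total charge is
$6\chi$, and
\be\label{trial}
\mu-\kappa=\sum_{e\in S}\sigma_e+\sum_{j=m}^{J-1}\sum_{e\in Z_j}\sigma_e
+(\kappa_J-\kappa)\ .
\ee
The discs $B_e$ of one generation have bounded overlap. Eq.~(\ref{edge}) and
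the Cauchy--Schwarz inequality over the $c\,4^j$ edges therefore give
\be
\Big\|\sum_{e\in Z_j}\sigma_e\Big\|
\le c\,2^{j}\cdot2^{-7j/4}\cdot2^{-j}\cdot2^{5j/4}\eps^{1/2}
=c\,2^{-j/2}\eps^{1/2}\ .
\ee
The same generation contributes at most $c(2^{-j/2}+\eps4^j)$ to $\eps N$. By
our choice of $J$, $\eps4^J\to0$, and the last term of Eq.~(\ref{trial}) has
norm $O(\eps^{2/3})$. Summing over $j$, we find
\be
\begin{split}
\limsup\ \eps^{-1/2}\|\mu-\kappa\|&\le\sqrt{M(S)/2}+c\,2^{-m/2}\ ,\\
\limsup\ \eps N&\le M(S)/2+c\,2^{-m/2}\ ,
\end{split}
\ee
with $c$ independent of $m$ and $S$. Now take $m$ large and $M(S)$ close to
$\T_m$, and use Eq.~(\ref{Tm}). For every $\eta>0$ and all sufficiently small
$\eps$ we obtain a configuration with
\be\label{upper}
\frac1\eps\int u^2\,dA\le\frac\T2+\eta\ ,\qquad \eps N\le\frac\T2+\eta\ .
\ee

\section{The Ground State}\label{S:ground}

\subsection{General Surfaces}

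Eqs.~(\ref{liminf}) and (\ref{upper}) show that $\min F_\eps\to\T$. Now take
any sequence with $F_\eps\to\T$, for example a sequence of ground states. By
Eq.~(\ref{liminf}) its limiting network has $M(T)=\T$, so the infimum is
attained. At $w=1$ the two sides of Eq.~(\ref{lower}) have the same total
mass, and hence are equal. For every Borel set $B$ the function
$w^{-1}\lambda_1(B)+w\lambda_2(B)$ is then smallest at $w=1$. This requires
\be
\lambda_1=\lambda_2=\frac12\,\tau(\theta)\,dl|_\Gamma\ ,
\ee
which proves (B) and Eq.~(\ref{main}).

To study the network, let $B_r(x)$ be a geodesic disc with $r$ below the
injectivity radius. Test Eq.~(\ref{screen}) with functions of the distance to
$x$ and use the coarea formula on $\Gamma$. For almost every $r$ we find that
$(\kappa-\nu)(B_r(x))$ is the absolutely convergent sum of $\pm\theta$ over
the points where $\Gamma$ crosses $\partial B_r(x)$. Since $\tau$ is periodic,
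continuous and subadditive,
\be\label{slice}
\tau\big(\kappa(B_r(x))\big)\le
\sum_{y\in\Gamma\cap\partial B_r(x)}\tau(\theta(y))\ .
\ee
Suppose that $x$ lies in a small closed disc on which $K\ne0$. Then
$0<|\kappa(B_r(x))|<1$ for all small $r$, uniformly in $x$, and the left side
is positive. Integrating over $r$ gives $\T>0$, which completes (A).

Eq.~(\ref{slice}) also shows that almost every small circle about $x$ meets
the part of $\Gamma$ where $\tau(\theta)>0$. This part therefore has length at
least $r$ inside $B_r(x)$. The original disc contains at least $c/r^2$
disjoint discs of radius $r$, so the length within it is at least $c/r$ for
every small $r$. This proves (C).

\subsection{The spherical crystal}

We turn to the coefficient $C_N$. It does not increase with $N$, because a
coincident pair of opposite charges can always be added. Setting $\eps=\T/2N$
in $C_N/4\pi\eps+\eps N\ge\min F_\eps$ gives $\liminf NC_N\ge\pi\T^2$.
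Conversely, set $\eps=(\T/2+\eta)/N$ in Eq.~(\ref{upper}). The trial state has
at most $N$ defects, so $NC_N\le4\pi(\T/2+\eta)^2$ for large $N$. This proves
the limit in Eq.~(\ref{CN}).

For the numerical bound we average Eq.~(\ref{slice}) over $x$. The centers of
the circles of radius $r$ which cross a line element $dl$ fill an area
$4\sin r\,dl$, by Poincar\'e's formula \cite{Santalo}. The right side
therefore averages to $M(T)\sin r/\pi$. Since $\kappa(B_r)=6(1-\cos r)$,
\be
\T\ \ge\ \frac{\pi\,\tau(6-6\cos r)}{\sin r}
\ee
for almost every $r\in(0,\pi)$, and by continuity for all of them. Choose
$\cos r=17/18$. Then $\sin^2r=35/324$ and $\tau(1/3)^2=13\zeta(3)/9\pi^3$,
which completes (D).

It is also easy to see why the straight boundaries of Ref.~\cite{BNT} stop
gaining energy as defects are added. Suppose a disc of radius $r$ is free of
defects. A bump function of unit height on this disc has
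$\la\kappa,\vp\ra$ of order $r^2$ and $\|\Delta\vp\|_{L^2}$ of order $1/r$, so
Eq.~(\ref{norm}) gives $C\ge c\,r^6$. A bounded number of geodesic arms always
leaves such a disc of fixed radius. Any ansatz of this kind keeps $C$ away
from zero, however many defects it contains.

\subsection{Fixed lattice spacing}

In Eq.~(\ref{energy}) the length of a five--seven pair is chosen by energy
minimization. The linear growth of $E$ does not depend on this freedom.
Suppose that all defects, apart from a bounded number, must form pairs of one
prescribed length $a$, and let $d=a/R\to0$.

Fix $m$ and $S$ as before, and now choose $4^{-J}$ comparable to $d^{1/2}$. On
each edge take $n_e=\lfloor|\theta_e|L_e/d\rfloor$ and replace $\theta_e$ by
$\theta_e'={\rm sign}(\theta_e)\,n_ed/L_e$. The pairs then have length exactly
$d$, and edges with $n_e=0$ are left empty. By Eq.~(\ref{tail}), $N\le c/d$.
The coefficient in Eq.~(\ref{edge}) becomes
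$c\,(|\theta'_e|^{3/4}L_ed)^{1/2}$, so the walls of generation $j$ contribute
at most $c\,2^{-j/4}d^{1/2}$ to $\|\mu-\kappa\|$.

Rounding leaves an extra charge $(\theta_e'-\theta_e)(\delta_y-\delta_x)$ on
each edge, with $|\theta_e'-\theta_e|\le d/L_e$. By Eq.~(\ref{osc}) below and
the Cauchy--Schwarz inequality, these charges contribute at most $c\,4^jd$ in
generation $j$. Both contributions sum to $O(d^{1/2})$, and the same bound
holds for $S$ and for $\kappa_J-\kappa$. Thus $\int u^2dA\le c\,d$ and
\be
E\le c\,\Big(K_0a+\frac{E_{core}}{a}\Big)R\ .
\ee
The constraint can only raise the minimum, so Eq.~(\ref{main}) remains a lower
bound. Unless $K\equiv0$, the energy is again exactly of order $R$, with no
logarithmic factor.

\section{Discussion and Conclusions}

For large surfaces, or small core energies, the disclination model of
Ref.~\cite{BNT} becomes a problem of optimal transport. Integer charges are
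spread over the Gaussian curvature along grain boundaries, at the cost per
unit length given by Eq.~(\ref{tension}). The formation of these boundaries,
their defect density and the equal sharing of energy between cores and strain
all follow from Eq.~(\ref{energy}). In contrast with the planar minimizers of
Ref.~\cite{Spadaro}, no network of finite length will do. On the sphere
perfect screening is approached at the rate $\pi\T^2/N$, and no arrangement
does better.

Several questions remain. We have characterized $\T$, and approximated it by
finite networks in Eq.~(\ref{Tm}), but we have not evaluated it for the
sphere. Nor do we know whether an optimal network has icosahedral symmetry.
The results are asymptotic, and are compatible with the unbranched scars seen
at moderate radius. They also concern the effective defect energy, which does
not tie Burgers vectors to the lattice directions or keep defects a minimum
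distance apart. We expect a similar network problem, with a different line
tension, to govern the defects of the Thomson problem, but we have not proved
this.

\appendix

\section{Local estimates}\label{A:local}

On the unit disc, or on a fixed triangle, the Sobolev and Poincar\'e
inequalities show that every $\vp\in H^2$ differs from some affine function by
at most $c\|\nabla^2\vp\|_{L^2}$ in the H\"older norm of exponent $7/8$. When
a region $Q$ of size $\ell\le c$ is rescaled to unit size,
$\|\nabla^2\vp\|_{L^2}$ is multiplied by $\ell$ and $\|\nabla\vp\|_{L^2}$ is
unchanged. In particular
\be\label{osc}
\sup_{x,y\in Q}|\vp(x)-\vp(y)|\le c\,\|\vp\|_{H^2(Q)}\ .
\ee
In the charts used below, the coordinate and covariant $H^2$ norms are
uniformly equivalent.

To prove Eq.~(\ref{edge}), write $\la\sigma_e,\vp\ra$ as a sum over the $n_e$
intervals. With arc length measured from its midpoint, one interval
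contributes
\be
\vp(\theta\ell/2)-\vp(-\theta\ell/2)-\theta\,[\vp(\ell/2)-\vp(-\ell/2)]\ .
\ee
This vanishes when $\vp$ is affine in normal coordinates about the midpoint.
Its modulus is therefore at most
\be\label{cell}
c\,|\theta|^{7/8}\,\ell\,\|\vp\|_{H^2(B)}\ ,
\ee
where $B$ is the disc of radius $\ell$ about the midpoint. These discs lie in
$B_e$ and have bounded overlap. Summing with the Cauchy--Schwarz inequality
gives Eq.~(\ref{edge}).

To prove Eq.~(\ref{quadrature}), write $\kappa=\rho\,d^2x$ on a reference
triangle, with $\rho$ smooth. A cell of size $\ell=2^{-j}$ contributes to
$\la\kappa-\kappa_j,\vp\ra$ the amount
\be
\rho(x_Q)\int_Q[\vp-\vp(x_Q)]\,d^2x
+\int_Q[\rho-\rho(x_Q)]\,[\vp-\vp(x_Q)]\,d^2x\ .
\ee
The first term vanishes for affine $\vp$, because $x_Q$ is the centroid. It is
thus at most $c\,\ell^3\|\vp\|_{H^2(Q)}$. The second obeys the same bound by
Eq.~(\ref{osc}). The sum over the $c\,\ell^{-2}$ cells is at most
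$c\,\ell^2\|\vp\|_{H^2}$, as required.

\section{The energy of a finite network}\label{A:wall}

The second part of Eq.~(\ref{sharp}) follows from the choice of $n_e$, which
also gives $\ell_e/\eps\to4/\tau(\theta_e)$. For the first part, let $\vp$ be
a test function in Eq.~(\ref{norm}). By the Sobolev inequality $\vp$ and
$\nabla\vp$ are bounded in $L^4$. All estimates below are uniform in $\vp$,
and the constants may depend on $S$.

Near an edge $e$ we use Fermi coordinates, with $s\in(0,L_e)$ the arc length
and $y$ the signed distance from $e$. The metric is $dy^2+(1+O(y^2))\,ds^2$.
Fix a small $\delta>0$. Choose smooth cutoffs $0\le\zeta_e\le1$, with disjoint
compact supports in these charts, such that $\zeta_e=1$ near the part of $e$
at distance at least $\delta$ from its ends. We split $\vp$ into $\zeta_e\vp$
and $(1-\zeta_e)\vp$.

Let $U_e$ be the flat potential of Eq.~(\ref{wallU}) for this wall. Since
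$\zeta_e$ vanishes near the ends of $e$,
\be
\la\sigma_e,\zeta_e\vp\ra
=\int U_e\,(\partial_s^2+\partial_y^2)(\zeta_e\vp)\,ds\,dy
=\int\zeta_eU_e\,\Delta\vp\,dA+r_e\ ,
\ee
where
\be
|r_e|\le c_\delta\int_{{\rm supp}\,\zeta_e}|U_e|\,
\big(|y|\,|\nabla^2\vp|+|\nabla\vp|+|\vp|\big)\,ds\,dy\ .
\ee
The potential $U_e$ is a fixed function of $(s/\ell_e,y/\ell_e)$. It is
periodic in the first variable, decays exponentially in the second, and has
only logarithmic singularities. By scaling,
$\|yU_e\|_{L^2}=O(\eps^{3/2})$ and $\|U_e\|_{L^{4/3}}=O(\eps^{3/4})$.
H\"older's inequality then gives $r_e=o(\eps^{1/2})$. Because the supports are
disjoint, Eq.~(\ref{wallE}) yields
\be
\Big|\sum_e\int\zeta_eU_e\,\Delta\vp\,dA\Big|^2
\le\sum_e\frac18L_e\ell_e\,\tau(\theta_e)^2+O(\eps^3)
=\frac\eps2\,M(S)+o(\eps)\ .
\ee

Only the intervals within $\delta$ of the ends contribute to
$\la\sigma_e,(1-\zeta_e)\vp\ra$, and there are at most $2\delta/\ell_e+2$ of
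them. The corresponding discs lie in a tube of area $O(\eps)$, on which $\vp$
and $\nabla\vp$ have $L^2$ norms $O(\eps^{1/4})$. The $H^2$ norm of
$(1-\zeta_e)\vp$ on this tube is therefore at most $c+c_\delta\,\eps^{1/4}$,
with $c$ independent of $\delta$. Eq.~(\ref{cell}) gives
\be
|\la\sigma_e,(1-\zeta_e)\vp\ra|
\le(c+c_\delta\,\eps^{1/4})\,(\delta\eps+\eps^2)^{1/2}\ .
\ee
Altogether,
$\limsup\eps^{-1/2}\|\sum_e\sigma_e\|\le\sqrt{M(S)/2}+c\sqrt\delta$. Letting
$\delta\to0$ proves Eq.~(\ref{sharp}).

\end{document}
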